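\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{\tilde p}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\title{The speed of the biased random walk on a Galton--Watson tree\\ is smooth but not analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lyons, Pemantle and Peres asked in 1997 whether the speed of the $\lambda$-biased random walk on a Galton--Watson tree is a real-analytic function of $\lambda$. We answer in the negative. If an individual can have fewer than two children, the Taylor series of the speed at $\lambda=1$ diverges, and we compute its exact rate of divergence. We also prove that the speed is infinitely differentiable in the whole ballistic phase, for every supercritical offspring law with finite mean. The derivatives are obtained by a perturbation method that allows a loss of weight at each order.
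\end{abstract}

\section{Introduction and statements}

Let $(p_k)_{k\ge0}$ be an offspring law with generating function $f$, mean $m\in(1,\infty)$ and extinction probability $q$. Consider the associated Galton--Watson tree, conditioned to be infinite. From a vertex with $\nu$ children, other than the root, the $\lambda$-biased walk moves to the parent with probability $\lambda/(\lambda+\nu)$ and to each child with probability $1/(\lambda+\nu)$. The walk is transient for $0<\lambda<m$ \cite{L90}. Its distance to the root divided by time converges almost surely to a constant $v(\lambda)$, the speed. Set $\lambda_c:=f'(q)$ if $p_0>0$ and $\lambda_c:=0$ if $p_0=0$. Then $v$ is positive exactly on $(\lambda_c,m)$ \cite{LPP96}. Two questions about this function are studied here.
\textit{
\begin{enumerate}[(I)]
\item How many derivatives does $v$ have on $(\lambda_c,m)$?
\item Is $v$ real-analytic on $(\lambda_c,m)$?
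\end{enumerate}}

Question (II) was raised by Lyons, Pemantle and Peres \cite[\S2]{LPP97}, together with their question on the monotonicity of $v$ (see \cite{BFS} and the survey \cite{BF}). The value $v(1)$ is explicit \cite{LPP95}, and the slope at the endpoint $m$ is given by the Einstein relation of \cite{BHOZ}. The closest earlier work, and the best answer to (I) that we know of, is due to Bowditch and Tokushige \cite{BT}. For offspring laws with an exponential moment, they use regeneration times to show that $v$ is differentiable on $(\sqrt{\lambda_c},m)$, the range where the walk obeys a central limit theorem. To our knowledge (II) has remained open.

Our starting point is a formula of A\"id\'ekon. Add a parent to the root of a tree, and let $\beta=\beta(\lambda)$ be the probability that the walk started at the root never visits this parent. Let $\beta'_0,\beta'_1,\dots$ be the values of $\beta$ for independent unconditioned Galton--Watson trees, and let $\nu$ be independent of them with law $(p_k)$. By \cite[Th.~1.1]{A}, for $\lambda\in(\lambda_c,m)$,
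\begin{equation}\label{aid}
v(\lambda)=\E\Big[\frac{(\nu-\lambda)\beta'_0}{\lambda-1+\sum_{i=0}^\nu\beta'_i}\Big]\Big/\,
\E\Big[\frac{(\nu+\lambda)\beta'_0}{\lambda-1+\sum_{i=0}^\nu\beta'_i}\Big].
\end{equation}
Both expectations are finite, and the fractions are read as $0$ when $\beta'_0=0$. The law of $\beta$ is not explicit. It is invariant under the recursion
\begin{equation}\label{rec}
\frac1\beta=1+\frac{\lambda}{\sum_i\beta_i},
\end{equation}
where the sum runs over the subtrees of the children of the root. Thus (I) and (II) concern the dependence of an invariant distribution on a parameter.

We borrow the approach of Ferr\'e, Herv\'e and Ledoux \cite{FHL} to such questions, which builds on \cite{KL,GL}. They treat Markov kernels, such as that of an autoregressive process, which are not continuous in the parameter for the operator norm and whose derivatives carry unbounded weights. Their remedy is a drift inequality that is uniform in the parameter and valid on a whole scale of spaces. Each differentiation is then paid for by one step along the scale. At a vertex with one child, (\ref{rec}) is the autoregressive map $1/\beta\mapsto1+\lambda/\beta$. Since (\ref{rec}) acts nonlinearly on laws, the theorems of \cite{FHL} do not apply as they stand. Their scheme does carry over, through inequality (\ref{DF}) below, and it answers (I). We then answer (II) by determining how the weights accumulate as the order of the derivative grows.

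\paragraph{Notations.} The \emph{backbone} of the tree consists of the vertices with infinitely many descendants. Given survival, it is a Galton--Watson tree without leaves. Its offspring law $(\tp_j)_{j\ge1}$ has generating function $(f(q+(1-q)s)-q)/(1-q)$ and mean $m$. Put
$$p:=\tp_1=f'(q)\in[0,1),\qquad d:=\min\{j:\tp_j>0\}.$$
Note that $p>0$ if and only if $p_0+p_1>0$, and that $p=p_1$ when $p_0=0$. We write $[y^K]F$ for the coefficient of $y^K$ in a power series $F$. The letters $c,C$ denote positive constants which may depend on the offspring law and change from line to line.

\begin{theo}\label{smooth}
The speed $v$ is infinitely differentiable on $(\lambda_c,m)$. It is real-analytic on $(\lambda_c,d)$.
\end{theo}

Compared with \cite{BT}, this gives all the derivatives, covers the interval $(\lambda_c,\sqrt{\lambda_c}\,]$, and requires only a finite mean. The next theorem is our main result.

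\begin{theo}\label{main}
If $p_0+p_1>0$, then
$$\limsup_{K\to\infty}\bigg(\frac{|v^{(K)}(1)|}{(K!)^2}\bigg)^{1/K}=\frac1{2\pi\log(1/p)}.$$
\end{theo}

In particular the Taylor series of $v$ at $1$ has radius of convergence zero. Since $d\ge2$ when $p_0=p_1=0$, the two theorems give the following dichotomy.

\begin{cor}
The speed is real-analytic at $\lambda=1$ if and only if $p_0=p_1=0$.
\end{cor}

\begin{ex}
Let each individual have one or two children with equal probabilities. The tree has bounded degrees and no leaves. The speed is positive and smooth on $(0,3/2)$, and analytic on $(0,1)$. It has no analytic continuation through $1$, and the limit superior in Theorem~\ref{main} equals $1/(2\pi\log2)$.
\end{ex}

The divergence comes from long stretches of the backbone without branching. A stretch of length $n$ has probability about $p^n$, and its conductance $(\lambda-1)/(\lambda^n-1)$ has poles at distance about $2\pi/n$ from $1$. This is the mechanism of Griffiths singularities \cite{G}. The same stretches govern the averaged return probability of the simple random walk \cite{P}, as in the trapping problem of Donsker and Varadhan \cite{DV}. The difficulty is to exclude cancellations when all configurations are summed. We write the Taylor coefficients as integrals over closed paths, and show that the dominant paths all contribute with the same sign.

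\begin{rem}
We do not decide whether $v$ is analytic at the points of $[d,m)$ other than $1$.
\end{rem}

\section{Proofs}

\begin{proof}[Proof of Theorem~\ref{smooth}]
The quantity $\beta$ is an effective conductance to infinity. It vanishes for a finite tree, and otherwise depends only on the backbone. From now on $\beta_1,\beta_2,\dots$ are its values for independent backbones. They are nonincreasing in $\lambda$, almost surely positive for $\lambda<m$, and at least $1-\lambda$ by comparison with a ray. Set
$$S_j:=\beta_1+\dots+\beta_j,\qquad g_j(\lambda):=\E\Big[\frac{S_j}{\lambda-1+S_j}\Big].$$

We first rewrite (\ref{aid}). Let $\nu'$ be the number of positive terms among $\beta'_1,\dots,\beta'_\nu$. It is binomial given $\nu$, and
$$\P(\nu'=0)=q,\qquad \P(\nu'=i)=(1-q)\tp_i\quad(i\ge1),\qquad \E[\nu-\nu';\nu'=i]=q(i+1)\tp_{i+1}\quad(i\ge0).$$
Given $\nu$ and $\nu'=i$, the mean of $\beta'_0/(\lambda-1+\sum_l\beta'_l)$ is $(1-q)g_{i+1}/(i+1)$, by exchangeability. So the expectations in (\ref{aid}), divided by $1-q$, equal
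$$(1-q)\sum_{i\ge1}\tp_i\,\frac{i\mp\lambda}{i+1}\,g_{i+1}+q\sum_{j\ge1}\tp_jg_j\mp\lambda qg_1 .$$
By (\ref{rec}) we have $\lambda g_1=\sum_{j\ge1}\tp_jg_j$. If $q>0$, then $g_1$ is finite, and hence $(\lambda-p)g_1=\sum_{j\ge2}\tp_jg_j$. Put $\omega(\lambda):=2q\lambda/((1-q)(\lambda-p))$, with $\omega:=0$ if $q=0$. We obtain
\begin{equation}\label{ND}
v=\frac{\cN}{\cD},\qquad
\cN:=\sum_{j\ge2}\tp_{j-1}\frac{j-1-\lambda}{j}\,g_j,\qquad
\cD:=\sum_{j\ge2}\Big(\tp_{j-1}\frac{j-1+\lambda}{j}+\omega\,\tp_j\Big)g_j>0 .
\end{equation}

Fix an interval $I=[\lambda_0,\lambda_1]\subset(0,m)$ containing $[1/2,1]$. For a random function $W$ on $I$ and $s\ge1$, set $\|W\|_s:=(\E\sup_I|W|^s)^{1/s}$. These norms form our scale. Let $\beta^{[h]}$ be the probability that the walk on a backbone reaches generation $h$ before the parent of the root. Then $\beta^{[0]}=1$, the recursion (\ref{rec}) leads from $h$ to $h+1$, and $\beta^{[h]}$ decreases to $\beta$. Let $U_h:=\log\beta^{[h]}$, and let an index $i$ refer to the subtree of the $i$th child. We have
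$$U_{h+1}=\sigma(\log S-\log\lambda),\qquad S:=\sum_ie^{U_{h,i}},\qquad\sigma(u):=-\log(1+e^{-u}).$$
All derivatives of $\sigma$ of positive order are bounded. For $\lambda\in I$ and every $i$,
$$\sigma'(\log S-\log\lambda)=\frac\lambda{\lambda+S}\le\zeta_i:=\frac{\lambda_1}{\lambda_1+\sum_{l\ne i}\beta_l(\lambda_1)} .$$
Moreover $S^{(l)}/S$ is a convex combination over $i$ of the quantities $e^{-U_{h,i}}(e^{U_{h,i}})^{(l)}$, which are polynomials in the derivatives of $U_{h,i}$. The chain rule therefore gives, for $k\ge1$,
$$|U_{h+1}^{(k)}|\le\max_i\zeta_i|U_{h,i}^{(k)}|+C_{k,I}\Big(1+\max_i\max_{1\le l<k}|U^{(l)}_{h,i}|\Big)^k .$$
Given the number of children, $\zeta_i$ is independent of the $i$th subtree. Bounding the $s$th power of each maximum by a sum, we get
\begin{equation}\label{DF}
\|U_{h+1}^{(k)}\|_s\le\delta_s\|U_h^{(k)}\|_s+C_{k,s,I}\Big(1+\sum_{1\le l<k}\|U_h^{(l)}\|_{ks}\Big)^k,
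\qquad\delta_s:=\Big(\E\sum_i\zeta_i^s\Big)^{1/s}.
\end{equation}
When there are at least two children, $\zeta_i<1$ almost surely. As $m<\infty$, dominated convergence gives $\E\sum_i\zeta_i^s\to p<1$, so $\delta_s<1$ for all large $s$. Since $U_0=0$, induction on $k$ yields
\begin{equation}\label{mom}
\sup_h\|U_h^{(k)}\|_s<\infty\qquad\text{for all }k\ge1\text{ and }s\ge1 .
\end{equation}

Now let $j\ge2$, $S:=\beta_1^{[h]}+\dots+\beta_j^{[h]}$ and $Z:=\lambda-1+S$. From $\beta_i^{[h]}\ge1-\lambda$ we get
$$Z\ge\max\big(S/2,\ |\lambda-1|,\ \beta_1^{[h]}\big).$$
Put $W:=2+\sup_I|U'_{h,1}|$. If $\lambda\in I$ and $|\lambda-1|\le1/W$, then $\beta_1^{[h]}(\lambda)\ge e^{-2}\beta_1^{[h]}(1-1/W)\ge e^{-2}/W$. Hence $1/Z\le e^2W$ on all of $I$. The $k$th derivative of $S/Z$ is the product of $S/Z\le2$ and a polynomial in the ratios $S^{(l)}/S$ and $Z^{(l)}/Z$. It follows that
$$\sup_I|(S/Z)^{(k)}|\le C_k\Big(1+\max_{i\le j}\max_{1\le l\le k}\sup_I|U_{h,i}^{(l)}|\Big)^k .$$
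By (\ref{mom}), the right side has mean at most $C_{k,I}\,j$, uniformly in $h$. Also $\E[S/Z]\to g_j$ pointwise as $h\to\infty$. By the Arzel\`a--Ascoli theorem, $g_j$ is smooth on $I$ and $\sup_I|g_j^{(k)}|\le C_{k,I}\,j$. Since $\sum_jj\tp_j<\infty$, the first assertion follows from (\ref{ND}).

For the second assertion, fix $\lambda_*\in(\lambda_c,d)$. Choose $\eta\in(0,1-\lambda_*/d)$ with $\lambda_*-1+(d+1)\eta>0$. This is possible because $d-\lambda_*/d>0$. Suppose that all the $\beta_i$ in (\ref{rec}) are complex numbers with real part at least $\eta$. For $\lambda=\lambda_*$, the right side of (\ref{rec}) then lies in the closed disc with diameter $[1,1+\lambda_*/(d\eta)]$. This is a compact subset of the open disc with diameter $[0,1/\eta]$, which is the image of $\{\mathrm{Re}\,\beta>\eta\}$ under inversion. By induction, $\mathrm{Re}\,\beta^{[h]}\ge\eta$ for all $h$ and all $\lambda$ in a deterministic complex disc around $\lambda_*$. On a smaller disc, $S/Z=1-(\lambda-1)/Z$ is holomorphic and bounded, uniformly in $h$, in $j\ge d+1$ and in the trees. Only such $j$ occur in (\ref{ND}), because $d=1$ when $q>0$. Vitali's theorem shows that $\cN$ and $\cD$ are analytic at $\lambda_*$.
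\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Here $0<p<1$. We use the variable $y:=(\lambda-1)/(\lambda+1)$, and set
$$\rho:=\frac1{\pi\log(1/p)},\qquad\tau_k:=(2k)!\,\rho^{2k}.$$

\emph{Closed paths.} For $j\ge2$, let $\T_j$ be the tree whose root $o$ has $j$ children, carrying independent backbones. Let $\P_j$ be the joint law of $\T_j$ and of the \emph{simple} random walk $(X_i)$ on it, started at $o$. Define a measure on pairs formed by a tree and a closed path by
$$\mu_j(F):=\sum_{t\ge0}\E_j\big[F(\T_j,X_0,\dots,X_{2t});\,X_{2t}=o\big].$$
For a closed path with $2t$ steps, write $b_i:=1-2/\deg X_i\in[0,1)$ and $\Lambda:=\sum_{i<2t}b_i$. We claim that
\begin{equation}\label{path}
g_j=1-\frac{\lambda-1}{\lambda+j-1}\,A_j(y),\qquad
A_j(y):=\mu_j\Big((1-y^2)^t\prod_{i<2t}(1-b_iy)^{-1}\Big).
\end{equation}
Indeed, give a step from a vertex $a$ the mass $\lambda/(\lambda+\deg a-1)$ if it goes towards $o$, and $1/(\lambda+\deg a-1)$ otherwise. For $a\ne o$ these are the transition probabilities of the biased walk. The excursions from $o$ thus have total mass $(j-S_j)/(\lambda+j-1)<1$, and the closed paths have total mass $(\lambda+j-1)/(\lambda-1+S_j)$. Half of the steps of a closed path go towards $o$. Its mass is therefore its simple random walk probability times
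$$\prod_{i<2t}\frac{\sqrt\lambda\,\deg X_i}{\lambda+\deg X_i-1}=\prod_{i<2t}\frac{\sqrt{1-y^2}}{1-b_iy},$$
which proves (\ref{path}).

We also need a form of the unimodularity of Galton--Watson trees \cite{LPP95,AL}. Let $\mu:=\sum_{j\ge2}j^{-1}\tp_{j-1}\mu_j$, and let $F\ge0$ be a function of the sequence $(\deg X_i)_{i<2t}$, with $t\ge1$. Join the roots $a,a'$ of two independent backbones by an edge. By the symmetry between the children of $o$, $\mu(F)$ is the expected sum of $F\prod_{i<2t}(\deg X_i)^{-1}$ over the closed paths whose first step is $(a,a')$. For the same reason it is the expected sum over those whose last step is $(a,a')$. Hence $\mu(F)$ is unchanged by cyclic shifts of the sequence. Let $N$ be the number of $i<2t$ with $\deg X_i\ge3$, so that $\Lambda\le N\le3\Lambda$. For shift-invariant $F$ we get
\begin{equation}\label{cyc}
\mu(NF)=\mu(2tF;\ \deg o\ge3).
\end{equation}

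\emph{The Taylor coefficients of $A_j$.} For $k\ge1$ and a closed path, put
$$H_k:=[y^{2k}]\ \frac{(1+y^2)^t}{(1-\sqrt k\,y)\prod_{i<2t}(1-b_iy)}\ \ge\ \binom tk .$$
Call the path \emph{good} if $t\ge k^{2.9}$ and $\Lambda\le k^{0.9}$, and \emph{bad} otherwise.

\begin{lem}\label{key}
The following bounds hold uniformly in $j\ge2$.
\begin{enumerate}[(i)]
\item $\P_j(X_{2t}=o)\le Ce^{-ct^{1/4}}$.
\item For large $k$, $\ \mu_j(H_k)\le\tau_ke^{Ck^{0.2}}\ $ and $\ \mu_j(H_k;\mathrm{bad})\le\tau_ke^{-ck^{0.2}}$.
\end{enumerate}
\end{lem}

We postpone the proof of this lemma and complete that of the theorem. For $y\in[-1/2,0]$, the factors $\sqrt{1-y^2}/(1-b_iy)$ lie in $[0,1]$, and their derivatives of each order are uniformly bounded. So $K$ differentiations of the integrand in (\ref{path}) cost a weight $C_K(1+t)^K$. By (i), the derivatives of $A_j$ on $[-1/2,0]$ are bounded uniformly in $j$, and its Taylor coefficients $A_{j,K}$ at $0$ can be computed under the integral. Set $T_{j,k}:=\mu_j\big(\binom tk\big)$. Replacing $1-y^2$ by $1+y^2$ replaces each term of the expansion by its modulus. Hence
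\begin{equation}\label{maj}
R_{j,k}:=\big|A_{j,2k}-(-1)^kT_{j,k}\big|+\sum_{i=1}^{2k}k^{i/2}|A_{j,2k-i}|\ \le\ \mu_j\Big(H_k-\binom tk\Big).
\end{equation}
Together with Lemma~\ref{key}, this gives
\begin{equation}\label{up}
|A_{j,K}|\le C\,K!\,\rho^Ke^{CK^{0.2}}\qquad(j\ge2,\ K\ge0).
\end{equation}

Next we bound $T_{2,k}$ from below. Let $n$ be even. With $\P_2$-probability $p^{n-2}$, all vertices at distance less than $n/2$ from $o$ have degree $2$. On this event the return probability at time $2t$ is at least $\frac2n\cos^{2t}(\pi/n)$, by the spectral decomposition of the walk killed outside a segment. Moreover
\begin{equation}\label{cot}
\sum_t\binom tk\cos^{2t}(\pi/n)=\frac{\cot^{2k}(\pi/n)}{\sin^2(\pi/n)} .
\end{equation}
Taking $n=2k/\log(1/p)+O(1)$ and using Stirling's formula, we obtain
\begin{equation}\label{low}
T_{2,k}\ge ck^{-3/2}\tau_k .
\end{equation}

The coefficient of $y^l$ in $(1-\sqrt k\,y)^{-1}\prod_i(1-b_iy)^{-1}$ is at most $(\sqrt k+\Lambda)^l$. Also $\binom t{k-l}\le\binom tk\big(\frac k{t-k}\big)^l$ for $t>k$. So on a good path
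\begin{equation}\label{good}
H_k\le\binom tk\sum_{l\ge0}\Big(\frac{k(\sqrt k+\Lambda)^2}{t-k}\Big)^l=\binom tk\big(1+O(k^{-0.1})\big).
\end{equation}
Put $\kappa_j:=(\tp_{j-1}+\omega(1)\tp_j)/j$ and $\Sigma_k:=\sum_{j\ge2}\kappa_jT_{j,k}$. As $\kappa_2\ge p/2$, (\ref{low}) gives $\Sigma_k\ge ck^{-3/2}\tau_k$. From (\ref{maj}), (\ref{good}) and Lemma~\ref{key}(ii),
\begin{equation}\label{err1}
\sum_{j\ge2}\kappa_jR_{j,k}=o(\Sigma_k).
\end{equation}
On a good path $N/(2t)\le2k^{-2}$. So (\ref{cyc}) and Lemma~\ref{key}(ii) also give
\begin{equation}\label{err2}
\sum_{j\ge3}\frac{\tp_{j-1}}j\,T_{j,k}=\mu\Big(\frac N{2t}\binom tk\Big)\le2k^{-2}\Sigma_k+\tau_ke^{-ck^{0.2}}=o(\Sigma_k).
\end{equation}

\emph{The Taylor coefficients of $v$.} Call $\limsup(|u_K|/K!)^{1/K}$ the \emph{type} of a formal series $\sum u_Ky^K$. Convergent series have type $0$. Sums, products and division by $y$ do not increase the largest type involved. Neither does taking the reciprocal of a series with nonzero constant term. This follows from the recursion for the coefficients of the reciprocal, since $\sum_{i=1}^K\theta^i/\binom Ki\to0$ for $0<\theta<1$. Finally, a substitution $y=\alpha w/(1-\alpha'w)$ with $\alpha\ne0$ multiplies the type by $|\alpha|$. One inequality follows from $[w^K]y^i=\binom{K-1}{i-1}\alpha^i\alpha'^{K-i}$ and $\binom{K-1}{i-1}i!\le K!/(K-i)!$, and the other from the inverse substitution. In our case $y=w/(2+w)$ with $w=\lambda-1$. So we must prove that the Taylor series of $v$ in $y$ has type $\rho$.

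By (\ref{ND}), (\ref{path}) and (\ref{up}), this type is at most $\rho$. Suppose that it is smaller than some $\rho_1<\rho$. Define
$$B_j:=\frac1{\lambda+j-1}\Big(\tp_{j-1}\frac{(j-1+\lambda)v-(j-1-\lambda)}j+\tp_j\,\omega v\Big).$$
By (\ref{path}), the identity $v\cD-\cN=0$ reads
\begin{equation}\label{id}
\sum_{j\ge2}B_jA_j=\frac1{\lambda-1}\sum_{j\ge2}(\lambda+j-1)B_j .
\end{equation}
We have $B_j=\kappa_j(\varphi_j+\psi_jv)$, where $\varphi_j$ and $\psi_j$ are holomorphic and uniformly bounded on a fixed disc around $y=0$. Hence the Taylor coefficients of $B_j$ satisfy $|B_{j,i}|\le C\kappa_j\,i!\,\rho_1^i$. Since $\sum_jj\kappa_j<\infty$, the right side of (\ref{id}) has type at most $\rho_1$.

The coefficient of $y^{2k}$ on the left side is $\sum_j\sum_iB_{j,i}A_{j,2k-i}$. For $1\le i\le\sqrt k/\rho_1$ we have $i!\rho_1^i\le k^{i/2}$, so these terms add up to $o(\Sigma_k)$ by (\ref{err1}). By (\ref{up}), the terms with $i>\sqrt k/\rho_1$ have total modulus at most $C\tau_ke^{Ck^{0.2}}(\rho_1/\rho)^{\sqrt k/\rho_1}=o(\Sigma_k)$. For $i=0$,
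$$B_{j,0}=v(1)\kappa_j-\frac{\tp_{j-1}}j\Big(1-\frac2j\Big),$$
and the last term vanishes when $j=2$. By (\ref{err1}) and (\ref{err2}), the coefficient of $y^{2k}$ is therefore $(-1)^k(v(1)+o(1))\Sigma_k$. As $v(1)>0$ and $\Sigma_k\ge ck^{-3/2}\tau_k$, the left side of (\ref{id}) has type at least $\rho$. This is a contradiction.
\end{proof}

It remains to prove Lemma~\ref{key}. A \emph{pipe} is a path of distinct vertices whose two ends have degree at least $3$ and whose other vertices have degree $2$. Its length $|e|$ is its number of edges. Below we consider locally finite trees in which every edge lies in a pipe. Extend each finitely supported real function $u$ on the vertices linearly along the edges, and set
$$\cE(u):=\int u'^2,\qquad\Gamma(u):=\sum_a(\deg a-2)\,u(a)^2 .$$
We say that the tree satisfies $\cI(L,\gamma)$ if
$$\cE(u)\ge(\pi/L)^2\int u^2+\gamma\,\Gamma(u)\qquad\text{for all such }u .$$
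This property persists when $L$ increases or $\gamma$ decreases. Given an integer $\ell\ge1$, a pipe is \emph{long} if its length exceeds $\ell$. A family of $r$ long pipes with total length $n$ and largest length $n_1$ has \emph{profile} $(r,n,n_1)$. The empty family has profile $(0,0,0)$. The profile of a tree is that of all its long pipes. The profile of a path is that of the long pipes of which it uses an edge.

Part (ii) of the next lemma is a stability estimate in the spirit of the Faber--Krahn inequality for metric graphs \cite{N}. It says that one pipe traps the walk strictly better than several pipes with the same total length.

\begin{lem}\label{hardy}
There are absolute constants $C_0\ge7\pi$, $C_1$ and $c_0\in(0,1/2]$ with the following properties.
\begin{enumerate}[(i)]
\item Let $J\ge1$ and $n\ge0$. If one pipe has length at most $n+J$ and all others have length at most $J$, then $\cI(n+C_0J,1/(7J))$ holds. In particular, if all pipes have length at most $J$, then $\cI(L,\pi/L)$ holds for $L\ge C_0J$.
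\item A tree with profile $(r,n,n_1)$ such that $n-n_1\ge C_1\ell$ satisfies $\cI(L,\pi/L)$ with $L=n-c_0(n-n_1)$.
\item Assume $\cI(L,\gamma)$ with $L\ge4$ and $0\le\gamma\le1/2$. Set
$$x:=\frac\pi{L+1},\qquad z:=\frac{\gamma L}{L+1},\qquad w(a):=\frac{\sqrt{1+x^2}}{\deg a-(\deg a-2)z}.$$
Let $Q(a,a'):=\sqrt{w(a)w(a')}$ for neighbours $a,a'$, and $Q(a,a'):=0$ otherwise. Then $\|Q\|\le1-1/(3L^3)$ on square-summable functions. Hence $G:=\sum_{i\ge0}Q^i$ has norm at most $3L^3$.
\end{enumerate}
\end{lem}

The \emph{$Q$-weight} of a path is the product of $Q$ over its steps. For a closed path, it equals the simple random walk probability times
$$M(x,z):=(1+x^2)^t\prod_{i<2t}(1-b_iz)^{-1}\ \ge1 .$$

\begin{lem}\label{cluster}
Let $L,\gamma,x,z$ be as in Lemma~\ref{hardy}(iii). Suppose that $\cI(L,\gamma)$ holds for all trees with profile $(r,n,n_1)$ or $(0,0,0)$. Then for $j\ge3$, with $C$ depending only on $p$,
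$$\mu_j\big(M(x,z);\ \text{the path has profile }(r,n,n_1)\big)\le p^n\,(L+n)^{C(r+1)} .$$
\end{lem}

We will use the following construction of $\T_j$. Start from a skeleton $\cS$ in which $o$ has $j$ children and the other vertices reproduce according to $(\tp_i)$ conditioned on $i\ge2$. Then replace the edges of $\cS$ by segments of independent lengths, with $\P(|e|=l)=(1-p)p^{l-1}$. For $j\ge3$ these segments are the pipes. For $j=2$ the two segments at $o$ form a single pipe. Given a set $\cP$ of edges of $\cS$, let $\cT_\cP$ be the tree in which each segment $e\notin\cP$ is shortened to length $\min(|e|,\ell)$.

\begin{proof}[Proof of Lemma~\ref{key}]
(i) Let $t\ge1$ and $\ell:=\lceil t^{1/4}\rceil$. When the walk enters a segment for the first time, the length of that segment is independent of the past. So the probability of entering a segment longer than $\ell$ within $2t$ steps is at most $2tp^\ell$. The other paths are paths of $\cT_\emptyset$, whose pipes have length at most $2\ell$. Apply Lemma~\ref{hardy}(i) and (iii) with $L=2C_0\ell$ and $\gamma=0$. The closed paths of length $2t$ in $\cT_\emptyset$ have total probability at most $\|Q\|^{2t}\le e^{-ct/\ell^3}$. This proves (i).

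(ii) Let $k$ be large and $\ell:=\lceil k^{0.1}\rceil$. The \emph{contribution} of a set of paths is the integral of $(1+t)H_k$ over it with respect to $\mu_j$. Call the set \emph{negligible} if its contribution is at most $\tau_ke^{-ck^{0.2}}$. Note that $\tau_k\ge(ck)^{2k}$. The series defining $H_k$ has nonnegative coefficients, so
\begin{equation}\label{cauchy}
H_k\le2x^{-2k}M(x,x)\qquad\text{for }0<x\le1/(2\sqrt k).
\end{equation}

If $t<k^{2.9}$ and $\Lambda\le k^{0.9}$, the choice $x=k^{-0.95}$ gives $H_k\le Ce^kk^{1.9k}$. Since $\mu_j(1+t)\le C$ by (i), these paths are negligible for every $j\ge2$. All other bad paths have $\Lambda>k^{0.9}$.

Assume now that $j\ge3$. The series $1/(1-y)$ dominates $1+y^2$ coefficientwise, so $H_k\le(3t+\sqrt k)^{2k}$. By (i), the paths with $t>k^5$ are negligible. So are the paths with $t\le k^5$ that enter a pipe longer than $k^2$, because their $\mu_j$-measure is at most $2k^{10}p^{k^2}$. The remaining paths have $t\le k^5$ and $n\le2k^7$. They have only polynomially many profiles, so it suffices to treat each profile separately.

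In the three cases below we choose $L$ with $k^{0.6}/2\le L\le Ck^7$, and we put $x=\pi/(L+1)$. Thus (\ref{cauchy}) applies, and the factor $(L+n)^{C(r+1)}$ of Lemma~\ref{cluster} is at most $k^{C(r+1)}$. We will use $r\le n/\ell$ and $r\le1+(n-n_1)/\ell$. Since $e^{-u}u^{2k}\le(2k)!$ for $u\ge0$, we also have
\begin{equation}\label{stir}
x^{-2k}p^n\le\tau_k\,p^{\,n-L-1}.
\end{equation}

\emph{Case 1: $n\le k^{0.6}$.} By Lemma~\ref{hardy}(i), we may apply Lemma~\ref{cluster} with $L=C_0k^{0.6}$ and $\gamma=\pi/L$, so that $z=x$. Since $p^nk^{Cn/\ell}\le1$, the contribution is at most $k^C(Ck^{0.6})^{2k}$, which is negligible.

\emph{Case 2: $n>k^{0.6}$ and $n-n_1>k^{0.2}$.} By Lemma~\ref{hardy}(i) and (ii), we may apply Lemma~\ref{cluster} with $L=n-c_0(n-n_1)$ and $\gamma=\pi/L$. Again $z=x$. By (\ref{stir}), the contribution is at most
$$\tau_k\,p^{\,c_0(n-n_1)}\,k^{C+C(n-n_1)/\ell},$$
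which is negligible.

\emph{Case 3: $n>k^{0.6}$ and $n-n_1\le k^{0.2}$.} By Lemma~\ref{hardy}(i), we may apply Lemma~\ref{cluster} with $L=n+C_0k^{0.2}$ and $\gamma=k^{-0.2}/7$. Now $z-x\ge ck^{-0.2}$, and $M(x,x)\le e^{-(z-x)\Lambda}M(x,z)$. By (\ref{stir}), the contribution is at most $\tau_ke^{Ck^{0.2}}$. On $\{\Lambda>k^{0.9}\}$ we gain a factor $e^{-ck^{0.7}}$, so that part is negligible.

This proves (ii) for $j\ge3$, even with $(1+t)H_k$ in place of $H_k$. Finally let $j=2$. For shift-invariant $F\ge0$, (\ref{cyc}) gives
$$\frac p2\,\mu_2(F;\Lambda>0)\le\mu(NF)\le\sup_{j\ge3}\mu_j(2tF).$$
This handles the paths with $\Lambda>0$. The bad paths with $\Lambda=0$ were treated at the start. A good path with $\Lambda=0$ stays in the interior of the pipe containing $o$, and that pipe has length $n$ with probability at most $np^{n-2}$. By (\ref{good}) and (\ref{cot}), the integral of $H_k$ over these paths is at most $C\sum_nn^3p^n(n/\pi)^{2k}\le k^C\tau_k$.
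\end{proof}

\begin{proof}[Proof of Lemma~\ref{hardy}]
Split each vertex $a$ of degree at least $3$ into $\deg a-2$ vertices of degree $3$, joined by pipes of length $0$. Then $\Gamma(u)$ is the sum of $u^2$ over the vertices of degree $3$. Choose a pipe $e_*$ and orient all other pipes away from it. Each vertex of degree $3$ has two outgoing pipes.

Suppose that a number $D_a>0$ is attached to each such vertex. For a pipe $e\ne e_*$ ending at $a'$, set $L_e:=|e|+D_{a'}$. Write $\xi:=\pi/L$. We claim that $\cI(L,\gamma)$ holds under the following two conditions.
\begin{enumerate}[(a)]
\item The ends $a,a'$ of $e_*$ satisfy $|e_*|+D_a+D_{a'}\le L$.
\item For each $a$, with outgoing pipes $e,e'$, there is $\Theta_a$ such that $\xi(L_e+L_{e'})\le\Theta_a\le\pi$ and $2\cot(\Theta_a/2)-\cot(\xi D_a)\ge\gamma/\xi$.
\end{enumerate}
Indeed, let $e$ be a pipe from $a$ to $a'$, parametrized by the distance $s$ to $a'$. The function $\psi(s):=\xi\cot(\xi(D_a{}_{'}+s))$ satisfies $\psi'=-\xi^2-\psi^2$. Expanding $\int_e(u'-\psi u)^2\ge0$ and integrating by parts gives
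$$\int_e(u'^2-\xi^2u^2)\ge\xi\cot(\xi L_e)\,u(a)^2-\xi\cot(\xi D_{a'})\,u(a')^2 .$$
On $e_*$, the same computation and (a) give the lower bound $-\xi\cot(\xi D_a)u(a)^2-\xi\cot(\xi D_{a'})u(a')^2$. Sum over all pipes, and use $\cot\theta+\cot\theta'\ge2\cot\frac{\theta+\theta'}2$ for $\theta,\theta'>0$ with $\theta+\theta'\le\pi$. The claim then follows from (b).

(i) Let $e_*$ be the exceptional pipe, and take $D_a=2J$ and $\Theta_a=6\xi J$. Condition (a) holds if $C_0\ge5$. Since $\xi J\le\pi/C_0$, for $C_0$ large we have $\Theta_a\le\pi$ and
$$2\xi\cot(3\xi J)-\xi\cot(2\xi J)=\frac1J\Big(\frac16+O(C_0^{-2})\Big)\ge\frac1{7J},$$
which is (b).

(ii) If $n_1\le n/(2C_0)$, then (i) gives $\cI(L,\pi/L)$ for all $L\ge n/2$, and we are done. Assume that $n_1>n/(2C_0)$. For $\Theta\in(0,\pi]$, define $\phi(\Theta)\in(0,\pi)$ by $\cot\phi(\Theta)=2\cot(\Theta/2)-1$. Then $\phi(\Theta)/\Theta\to1/4$ as $\Theta\to0$, and $\phi(\pi)=3\pi/4$. For $\Theta<\pi$ we have $\phi(\Theta)<\Theta$, because
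$$2\cot(\Theta/2)-\cot\Theta=\tfrac32\cot(\Theta/2)+\tfrac12\tan(\Theta/2)\ge\sqrt3>1 .$$
Hence there are $\theta_0>0$ and $\alpha\in(1/3,1)$ such that $\phi(\Theta)\le\Theta/3$ on $(0,\theta_0]$ and $\phi(\Theta)\le\alpha^2\Theta$ on $(0,\pi]$. Set $c_0:=\min\big((1-\alpha)/2,\,1/(4C_0)\big)$.

Let $e_*$ be a longest pipe, and let $s_a\le n-n_1$ be the total length of the long pipes beyond $a$. Take
$$D_a:=\alpha s_a+2\ell,\qquad\Theta_a:=\xi(s_a+6\ell)\ \ge\ \xi(L_e+L_{e'}).$$
If $C_1$ is large, then $n_1+\alpha(n-n_1)+4\ell\le L$, which is (a). Likewise $n-n_1+6\ell\le L$, so $\Theta_a\le\pi$. As $\gamma=\xi$, condition (b) reduces to $\phi(\Theta_a)\le\xi D_a$. If $\Theta_a\le\theta_0$, this follows from $\phi(\Theta_a)\le\xi(s_a/3+2\ell)$. Otherwise $s_a+6\ell\ge\theta_0n/(2\pi)\ge\theta_0C_1\ell/(2\pi)$. For $C_1$ large this implies $\alpha^2(s_a+6\ell)\le\alpha s_a$, and again $\phi(\Theta_a)\le\xi D_a$.

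(iii) Let $u$ be finitely supported and $\varphi:=u/\sqrt w$. We have
$$\frac1{w(a)}\ge\Big(1-\frac{x^2}2\Big)\deg a-z(\deg a-2),\qquad\frac12\sum_a\deg a\ u(a)^2=\int u^2+\frac{\cE(u)}6 .$$
Therefore
$$\langle\varphi,\varphi-Q\varphi\rangle\ge\Big(1-\frac{x^2}6\Big)\cE(u)-x^2\int u^2-z\Gamma(u)
\ge\Big(\frac1{L+1}-\frac{x^2}6\Big)\cE(u)\ge\frac{\cE(u)}{3L}.$$
On the other hand $\|\varphi\|^2\le\sum_a\deg a\ u(a)^2\le L^2\cE(u)$. Since $Q$ is symmetric with nonnegative entries, the bound on $\|Q\|$ follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cluster}]
For $r=0$, the closed paths in question have total $Q$-weight at most $3L^3$, by Lemma~\ref{hardy}(iii) in $\cT_\emptyset$. Let $r\ge1$. Condition on $\cS$, and fix a set $\cP$ of $r$ edges of $\cS$. The \emph{nodes} are $o$, the ends of the edges of $\cP$, and the last common ancestors of pairs of these vertices. There are at most $4r+1$ nodes. Each node $a'\ne o$ forms a \emph{link} $(a,a')$ with the nearest node $a$ among its strict ancestors. The edges of $\cP$ are links, and we call the other links \emph{free}. For a free link, let $F_\cP(a,a')$ be the total $Q$-weight of the paths from $a$ to $a'$ that use only pipes outside $\cP$ of length at most $\ell$. It does not depend on the lengths of the pipes of $\cP$.

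Suppose that the pipes of $\cP$ are long, with profile $(r,n,n_1)$. Consider a closed path from $o$ that enters exactly these long pipes. It is a path of $\cT_\cP$, with the same $Q$-weight. It crosses each free link in both directions. For each free link and each direction, select a crossing that meets no node between its two ends. Such a crossing uses no pipe of $\cP$. For each link $(a,a')\in\cP$, select a step from $a$ into the pipe and a step from the pipe back to $a$. The product of the weights of these two steps is at most $4/\deg a$.

We have selected at most $8r$ pieces, with no step in common. They can occur in at most $(8r)!$ orders. Once the order is fixed, the rest of the path consists of at most $8r+1$ paths of $\cT_\cP$ with prescribed ends. By Lemma~\ref{hardy}(iii), summing over each of them gives a factor at most $3L^3$. The total $Q$-weight of the closed paths considered is thus at most
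$$(8r)!\,(3L^3)^{8r+1}\,Y_\cP,\qquad
Y_\cP:=\prod_{(a,a')\text{ free}}F_\cP(a,a')^2\prod_{(a,a')\in\cP}\frac4{\deg a}.$$
Given $\cS$, the lengths of the pipes of $\cP$ are independent of $Y_\cP$, and they add up to $n$ with probability at most $n^rp^{n-r}$. So the quantity to be estimated is at most
\begin{equation}\label{last}
(8r)!\,(3L^3)^{8r+1}\,n^rp^{n-r}\ \E\sum_{|\cP|=r}Y_\cP .
\end{equation}

Let $G_\emptyset$ be the operator $G$ of the tree $\cT_\emptyset$. Whatever the lengths are, $F_\cP(a,a')\le G_\emptyset(a,a')$, and
$$\sum_{a'}G_\emptyset(a,a')^2\le\|G_\emptyset\|^2\le9L^6 .$$
The nodes and links form a rooted tree with at most $4r+1$ vertices and $r$ marked edges. There are at most $(2r)^{Cr}$ such shapes. Fix a shape, and sum over the positions of its nodes in $\cS$, starting from the leaves. Each free link gives a factor at most $9L^6$. Each marked link gives a factor at most $4$, since $a'$ is then a child of $a$ in $\cS$. Hence $\sum_\cP Y_\cP\le(2r)^{Cr}(9L^6)^{4r}$. Inserting this in (\ref{last}), and using $r\le n$ and $L\ge4$, proves the lemma.
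\end{proof}

\end{document}
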